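\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
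\newcommand{\cS}{\mathcal S}
\newcommand{\inn}[1]{\langle#1\rangle}

\title[Ambient Metrics and Band Width without Spin]{Positive Scalar Curvature on Foliations:\\ Ambient Metrics and Band Width without Spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp leafwise band width inequality with no spin or index-theoretic hypothesis. For a closed manifold $N$, orientable if $\dim N\le3$, the inequality holds for all foliations of $N\times[-1,1]$ transverse to the boundary if and only if $N\times\bS^1$ has no metric of positive scalar curvature. The main step transfers lower bounds on leafwise scalar curvature to the ambient manifold. In particular, every closed manifold carrying a foliation of positive leafwise scalar curvature has a metric of positive scalar curvature, which answers a question of Zhang.
\end{abstract}

\maketitle
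\tableofcontents

\section{Introduction}

Since the work of Connes \cite{Con86} and Zhang \cite{Zha17}, many Dirac operator obstructions to positive scalar curvature have been extended to foliations. We show that on a closed manifold every obstruction extends, and we apply the method to the width of bands.

A \emph{band} is a compact connected manifold $W$ whose boundary is divided into two nonempty unions of components $\partial_\pm W$. In a \emph{foliated band} $(W,F)$, the subbundle $F\subseteq TW$ is smooth, integrable, transverse to $\partial W$ and of rank $q\ge2$. Fix a metric $g^F$ on $F$. We write $k^F$ for the scalar curvature of the leaves and $H^F$ for the mean curvature of their boundaries, normalized to be $1$ for the Euclidean unit ball. The infimal length of leafwise curves from $\partial_-W$ to $\partial_+W$ is denoted by $\wid_F(W)\in(0,\infty]$.

For product bands, Chen's foliated form of Gromov's band width conjecture \cite[\S11.12]{Gro18} reads as follows.

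\begin{conj}[{\cite[Conj.~1.8\,(1)]{Che26}}]\label{conj}
Let $N$ be a closed manifold with no metric of positive scalar curvature, and let $W=N\times[-1,1]$. If $q\ne5$ and $k^F\ge\alpha^2q(q-1)$ with $\alpha>0$, then $\wid_F(W)<\frac{2\pi}{\alpha q}$.
\end{conj}

The more precise comparison statement starts from the bounds
\begin{equation}\label{bounds}
k^F\ge\alpha^2q(q-1),\qquad H^F|_{\partial_\pm W}\ge\mp\alpha\tan\Big(\frac{\alpha qt_\pm}{2}\Big),
\end{equation}
where $-\frac{\pi}{\alpha q}<t_-<t_+<\frac{\pi}{\alpha q}$, and asserts that
\begin{equation}\label{width}
\wid_F(W)\le t_+-t_-.
\end{equation}
Since $H^F$ is bounded, this implies the inequality in Conjecture \ref{conj}.

For $F=TW$, the estimate \eqref{width} was obtained by Cecchini--Zeidler \cite{CZ24} for a class of spin bands and by R\"ade \cite{Rad23} in low dimensions. For foliations, Chen \cite[Thm.~1.4]{Che26} proved it when $W$ is spin and $(W,F)$ has \emph{infinite vertical $\widehat A$-cowaist}. If $\dim W$ is odd, this means that there are Hermitian bundles $\mathbf E\to W$ with arbitrarily small curvature along $F$ and $\inn{\widehat A(\partial_-W)\operatorname{ch}\mathbf E,[\partial_-W]}\neq0$. If $\dim W$ is even, the condition is imposed on $W\times\bS^1$. The later long neck estimates of Chen--Su \cite{CS26} also need a spin structure on the manifold or on $F$.

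\begin{defn}
A \emph{core} of a band $W$ is a compact codimension zero submanifold $V\subset\Int W$ such that $W\setminus V$ is the disjoint union of an open neighborhood of $\partial_-W$ and an open neighborhood of $\partial_+W$.
\end{defn}

Our main theorem is the following. Case (2) is Chen's theorem, which comes out of the same argument.

\begin{thm}\label{main}
Let $(W,F)$ be a foliated band satisfying \eqref{bounds}. Then \eqref{width} holds in each of the following cases:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item no core of $W$ has a metric of positive scalar curvature with minimal boundary;
\item $W$ is spin and $(W,F)$ has infinite vertical $\widehat A$-cowaist.
\end{enumerate}
\end{thm}

\subsection*{(I) The hypothesis is optimal for product bands}
The constant in \eqref{width} is attained by warped products \cite{Gro18,Che26}. We can also say exactly which product bands satisfy the inequality.

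\begin{thm}\label{product}
Let $N$ be a closed connected manifold of positive dimension, orientable if $\dim N\le3$, and let $W=N\times[-1,1]$. The following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $N\times\bS^1$ has no metric of positive scalar curvature;
\item \eqref{bounds} implies \eqref{width} for every foliated band $(W,F)$ and every $g^F$;
\item the Riemannian metrics on $W$ of scalar curvature at least $1$ have bounded width.
\end{enumerate}
\end{thm}

Rosenberg's $\bS^1$-stability conjecture \cite[Conj.~1.24]{Ros07} predicts (1) whenever $\dim N\ne4$ and $N$ has no metric of positive scalar curvature. For orientable $N$ this is known when $\dim N\le6$ \cite{Rad23}. Generic regularity of homological area minimizers \cite{Sma93,CMS23,CMSW25} extends it to $\dim N\le10$; compare \cite[Thm.~1.2]{Che26}.

\begin{cor}
Conjecture \ref{conj} and its refinement \eqref{width} hold for every rank $q\geq 2$ if $N$ is orientable, $\dim N\le10$ and $\dim N\ne4$.
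\end{cor}

In arbitrary dimension, Theorem \ref{product} applies to spin manifolds with nonzero Rosenberg index, by \cite{Zei22}. By the recent preprints \cite{Jia26} and \cite{OAI26a}, it also applies to Schoen--Yau--Schick manifolds and to rationally essential manifolds.

\subsection*{(II) From the leaves to the ambient manifold}
Zhang asked whether a closed manifold carrying a foliation with $k^F>0$ has a metric of positive scalar curvature; see \cite{Zha17} and \cite[Problem~1.9]{Che26}. He proved this for simply connected manifolds of dimension at least five. Gromov and Hanke \cite[Conj.~6.5]{GH24} conjectured the weaker statement that such a manifold, if orientable, is dominated by one of positive scalar curvature. The next theorem settles both questions.

\begin{thm}\label{transfer}
Let $(M,g)$ be a closed Riemannian manifold, let $F\subseteq TM$ be a smooth integrable subbundle, and put $g^F=g|_F$. For every $\varepsilon>0$ there are a Riemannian metric $G\ge g$ and a function $f\in C^\infty(M)$ with
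\[
k_G+2\Delta_Gf-|df|_G^2>k^F-\varepsilon .
\]
If $k^F>0$, then $M$ admits a metric of positive scalar curvature.
\end{thm}

\subsection*{(III) Method and earlier work}
Let $u$ be a metric on $TM/F$, and let $\xi$ be half of its logarithmic derivative along the leaves. Passing from the leaves to $M$ by an adiabatic limit costs $|\xi|^2$ in weighted scalar curvature $R$. Connes avoids this loss by working on the bundle of all such metrics. We stay on $M$ and change the metric of the leaves.

The motivation is a formal flow: stretch the leaves by $\xi\otimes\xi$ while $u$ follows the harmonic map heat flow. The space of Euclidean metrics has nonpositive curvature, so $R-a|\xi|^2$ increases at a rate comparable to $a|\xi|^4$. This allows $a$ to be raised slowly from nearly $0$ to $1$. A similar quantity occurs in the coupled Ricci flow of \cite{Mul12}. We make no claim about existence for this flow. The proof uses finitely many scalar elliptic equations instead.

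The curvature formula for one such equation is a form of the Schoen--Yau identity for Jang graphs \cite{SY81}. Shortening a map to Euclidean space by successive graph deformations, one for each coordinate, is the method of \cite{OAI26a}; see \cite{OAI26b} for a weighted version. The new issue here is that the target is curved and is twisted by the holonomy, so it has no invariant coordinates. Our proofs do not rely on these preprints.

\subsection*{(IV) What is not proved}
For $\dim N\ge5$, Theorem \ref{product} shows that Conjecture \ref{conj}, Gromov's conjecture and Rosenberg's conjecture are equivalent for each $N$. We do not prove Rosenberg's conjecture in the remaining cases, such as $\dim N\ge11$. Nor do we decide Conjecture \ref{conj} for four-manifolds that violate $\bS^1$-stability. We also do not treat part (2) of \cite[Conj.~1.8]{Che26}, where only the boundary foliation is obstructed.

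That conjecture is worded for arbitrary bands, but a condition on $\partial_-W$ alone cannot suffice. For $n\ge3$, take the product of $\mathbb T^{n-2}$ with a hemisphere and attach a long cylinder $\bS^{n-1}\times[0,l]$ by a Gromov--Lawson neck \cite{GL80}. The resulting bands have $\partial_-W=\mathbb T^{n-1}$, uniformly positive scalar curvature and unbounded width.

\medskip
\noindent{\bf Organization of the paper.}
Section \ref{s2} contains the curvature identities, and Section \ref{s3} solves a capillary equation along the leaves. Theorem \ref{transfer} is proved in Section \ref{s4}. Theorems \ref{main} and \ref{product} are proved in Section \ref{s5}.

\section{Weighted Scalar Curvature}\label{s2}

We introduce the weighted scalar curvature in Section \ref{s21}. We then compute its behavior under a rank one change of metric and in the adiabatic limit.

\medskip
\noindent{\bf Notation Conventions.}
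In Sections \ref{s2}--\ref{s4}, $(M,F)$ is a closed smooth foliated manifold, and $F=TM$ is allowed. Metrics, forms, vector fields and derivatives are taken along the leaves unless stated otherwise. They are assumed to be \emph{leafwise smooth}: all derivatives along the leaves exist and are continuous on $M$. We use full tensor norms and write
\[
(d\theta)_{ab}=\nabla_a\theta_b-\nabla_b\theta_a,\qquad \tr(\nabla Y)^2=\nabla_aY^b\nabla_bY^a.
\]
Recall that
\begin{equation}\label{bochner}
\diver(\nabla_YY)=\tr(\nabla Y)^2+Y(\diver Y)+\Ric(Y,Y).
\end{equation}

\subsection{Weighted Divergences}\label{s21}

A \emph{weighted divergence} is an operator on vector fields of the form $\delta=\diver_g-\zeta$, where $\zeta$ is a one-form, not necessarily closed. This class of operators does not depend on $g$. Put
\[
R(g,\delta)=k_g+2\diver_g\zeta^\sharp-|\zeta|_g^2 .
\]
For exact $\zeta$, this is Perelman's weighted scalar curvature \cite{Per02}. For every vector field $X$, the definition gives
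\begin{equation}\label{weight}
R\big(g,\delta-g(X,\cdot)\big)=R(g,\delta)+2\delta X-|X|_g^2 .
\end{equation}
For a hypersurface with unit normal $\nu$, let $\diver\nu$ be its unnormalized mean curvature, and let $\delta\nu=\diver\nu-\zeta(\nu)$.

\begin{lem}\label{spectral}
On a compact Riemannian manifold $(V,g)$ with outward normal $\nu$, every Lipschitz function $\phi$ satisfies
\[
\int_V\big(4|d\phi|^2+k_g\phi^2\big)+2\int_{\partial V}(\diver\nu)\phi^2\ge\int_VR(g,\delta)\phi^2+2\int_{\partial V}(\delta\nu)\phi^2 .
\]
\end{lem}
\begin{proof}
By the divergence theorem, the difference is $\int_V|2d\phi+\phi\zeta|^2$.
\end{proof}

\subsection{Rank One Changes of Metric}

Given a one-form $\theta$ and a constant $s>0$, define
\begin{equation}\label{graphdata}
g'=g+s\,\theta\otimes\theta,\qquad w=(1+s|\theta|_g^2)^{1/2},\qquad Y=w^{-1}\theta^\sharp ,
\end{equation}
where $\sharp$ refers to $g$. Then $g'^{-1}=g^{-1}-sY\otimes Y$.

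\begin{lem}\label{graph}
Suppose $\delta Y=h-f/w$ for functions $h$ and $f$. Then
\begin{equation}\label{jang}
R(g',\delta-sf\theta)=R(g,\delta)+s\big\{2Y(h)+h^2-f^2+Q\big\},
\end{equation}
where
\begin{equation}\label{Q}
Q\ge w^{-2}|\nabla\theta|_{g'}^2-|d\theta|_{g'}^2,\qquad \big|Q-\tr(\nabla Y)^2\big|\le9s|\theta|_g^2|\nabla\theta|_g^2 .
\end{equation}
\end{lem}
\begin{proof}
Multiplying $\theta,h,f$ by $\sqrt s$, we may assume $s=1$. Put $A=g'^{-1}$ and $\Gamma=\nabla^{g'}-\nabla$. If $\delta=\diver_g-\zeta$, then $\delta=\diver_{g'}-\zeta'$ with $\zeta'_a=\zeta_a+\Gamma^b_{ba}$. Moreover,
\begin{gather*}
\Ric'_{ab}=\Ric_{ab}+\nabla_c\Gamma^c_{ab}-\nabla_a\Gamma^c_{cb}+\Gamma^c_{ce}\Gamma^e_{ab}-\Gamma^c_{ae}\Gamma^e_{bc},\\
\nabla_cA^{ab}=-\Gamma^a_{ce}A^{eb}-\Gamma^b_{ce}A^{ae}.
\end{gather*}
Let $T^c=-\nabla_bA^{bc}=A^{ab}\Gamma^c_{ab}+A^{ac}\Gamma^b_{ba}$ and $Q_0=A^{ab}\Gamma^c_{ae}\Gamma^e_{bc}$. Substitution gives
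\[
R(g',\delta)=A^{ab}(\Ric_{ab}+2\nabla_a\zeta_b-\zeta_a\zeta_b)+\diver T-2\zeta(T)+Q_0 .
\]
Here $T=\nabla_YY+(\diver Y)Y$, so \eqref{bochner} yields
\[
R(g',\delta)=R(g,\delta)+2Y(\delta Y)+(\delta Y)^2+Q,\qquad Q=\tr(\nabla Y)^2+Q_0 .
\]
Since $g'(Y,\cdot)=w\theta$, formula \eqref{weight} for $g'$ and $X=fY/w$ gives \eqref{jang}.

Split $\nabla\theta=S+K$ into its symmetric and skew parts. Then $\nabla_aY^b=w^{-1}A^{bc}\nabla_a\theta_c$ and
\[
g'_{ce}\Gamma^e_{ab}=S_{ab}\theta_c+\theta_aK_{bc}+\theta_bK_{ac}.
\]
This proves the second inequality in \eqref{Q}. With all norms and contractions taken in $g'$, it also gives
\begin{gather*}
\tr(\nabla Y)^2=w^{-2}(|S|^2-|K|^2),\\
Q_0=|S\theta-K\theta|^2-2|K\theta|^2-(1-w^{-2})|K|^2 .
\end{gather*}
As $|\theta|_{g'}\le1$, we get $Q\ge w^{-2}|S|^2-3|K|^2$. The first inequality follows from $d\theta=2K$.
\end{proof}

\subsection{The Adiabatic Limit}

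Let $E=TM/F$, with its leafwise flat Bott connection $\nabla^B$. For a metric $u$ on $E$, let $\cS_u$ be the bundle of $u$-symmetric endomorphisms with the trace inner product. Define an $\cS_u$-valued one-form $\xi_u$ by $\nabla^Bu=2u(\xi_u\,\cdot,\cdot)$.

\begin{lem}\label{adiabatic}
Let $g,\delta,u$ be smooth, and identify $E$ with a complement of $F$. For the Riemannian metrics $G_\beta=g\oplus\beta^{-2}u$ on $M$, there are weighted divergences $\delta_\beta$ on $TM$ such that
\[
R(G_\beta,\delta_\beta)\longrightarrow R(g,\delta)-|\xi_u|_g^2\qquad\text{uniformly as }\beta\to0 .
\]
\end{lem}
\begin{proof}
In a foliation chart $(x,y)$, substitute $y=y_0+\beta\tilde y$. Then $G_\beta$ converges smoothly, and locally uniformly in $y_0$, to
\[
g(x,y_0)+u_{ab}(x,y_0)\,d\tilde y^ad\tilde y^b.
\]
The frame $\partial/\partial y^a$ of $E$ is Bott parallel. With $\tau=\tr\xi_u$, the limit metric therefore has scalar curvature $k_g-2\diver_g\tau^\sharp-|\tau|^2-|\xi_u|^2$. Also, $\diver_{G_\beta}X=\diver_gX+\tau(X)$ for $X\in\Gamma(F)$. Write $\delta=\diver_g-\zeta$ and take $\delta_\beta=\diver_{G_\beta}-(\zeta+\tau)$, extending the forms by zero on $E$. All terms containing $\tau$ cancel in the limit.
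\end{proof}

\section{A Leafwise Capillary Equation}\label{s3}

The next result is used only as an existence statement. The constants in its proof may depend on all the data.

\begin{prop}\label{pde}
Fix $g$, $\delta$, a one-form $\xi$, a constant $s>0$ and an open interval $I$. Let $B(x,v,t)$ be leafwise smooth on $M\times I\times[0,\infty)$, where the last two variables count as leaf directions. Assume that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\partial_vB>0$;
\item $B$ tends to $-\infty$ and $+\infty$ at the two ends of $I$, uniformly in $(x,t)$;
\item $B=b(x,v)-f(x)(1+st)^{-1/2}$ for all $t$ larger than some $L$.
\end{enumerate}
Then there is a leafwise smooth $v\colon M\to I$ such that $\theta=\xi+dv$ satisfies $\delta Y=B(x,v,|\theta|^2)$, with $Y$ as in \eqref{graphdata}.
\end{prop}
\begin{proof}
By scaling, assume $s=1$. Choose an increasing diffeomorphism $b_0\colon I\to\R$. For $\tau\in[0,1]$, replace $\xi$ by $\tau\xi$ and $B$ by $\tau B+(1-\tau)b_0$. There is a constant solution at $\tau=0$.

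{\bf Step 1: A priori estimates.} We have $\delta Y\le C$ at a maximum of $v$ on $M$, and $\delta Y\ge-C$ at a minimum. Hence $v$ takes values in a fixed compact subinterval of $I$.

For $A=g^{-1}-Y\otimes Y$, differentiating $w$ gives
\begin{equation}\label{angle}
A\,d\log w=\nabla_YY-w^{-1}(\iota_Yd\theta)^\sharp .
\end{equation}
Consider a maximum point of $w$ on $M$, and suppose $|\theta|^2>L$ there. At this point $dw=0$ and $\nabla Y=w^{-1}\nabla\theta^\sharp$. Since $d\theta=\tau\,d\xi$, we get $\tr(\nabla Y)^2\ge|\nabla Y|^2-C$. Taking the divergence of \eqref{angle} and using \eqref{bochner}, we find
\[
0\ge|\nabla Y|^2+Y(\delta Y)-C(1+|\nabla Y|).
\]
On the other hand, $Y(\delta Y)=\partial_vB\cdot dv(Y)+O(1)$ and $dv(Y)\ge w-C$. So $w$ is bounded, and the equation is uniformly elliptic on the plaques. The interior H\"older gradient estimate and Schauder theory \cite[Chs.~6, 13]{GT01} now bound all leafwise derivatives of $v$.

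{\bf Step 2: Linear theory.} Fix $0<\gamma<1$ and a finite regular foliated atlas. Let $\cC^{j,\gamma}$ be the Banach space of continuous functions on $M$ with uniformly bounded $C^{j,\gamma}$ norms on the plaques. By Arzel\`a--Ascoli, their leafwise derivatives up to order $j$ are continuous on $M$.

We claim that a leafwise elliptic operator $P$ with coefficients in $\cC^{0,\gamma}$ and negative zeroth order coefficient is an isomorphism $\cC^{2,\gamma}\to\cC^{0,\gamma}$. The maximum principle on $M$ and the interior Schauder estimates give $\|v\|_{2,\gamma}\le C\|Pv\|_{0,\gamma}$. By the linear continuity method, it suffices to solve $\Delta v-v=\phi$.

The leaves and their universal covers are complete and have bounded geometry. On each of them, exhaustion gives a solution with $|v|\le\sup|\phi|$, and bounded solutions are unique by the Omori--Yau principle. Suppose $x_j\to x$ in $M$. Compact pieces of the universal cover of the leaf through $x$ have trivial holonomy. They therefore immerse into the leaves through $x_j$, by maps converging smoothly to the covering map. The pulled back solutions subconverge to a bounded solution, so $v(x_j)\to v(x)$ by uniqueness. This proves the claim.

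{\bf Step 3: Continuation.} The linearized equation has zeroth order coefficient $-\partial_vB<0$. The implicit function theorem gives a branch of solutions $v_\tau\in\cC^{2,\gamma}$, which are leafwise smooth by elliptic regularity. Steps 1 and 2 bound $\partial_\tau v_\tau$ in $\cC^{2,\gamma}$. Hence the branch extends to $\tau=1$.
\end{proof}

\section{Stretching the Leaves}\label{s4}

In this section we prove the following statement, from which Theorem \ref{transfer} follows quickly.

\begin{thm}\label{stretch}
Let $g^F$ and $\delta^F$ be a smooth metric and a smooth weighted divergence on $F$. For every $\varepsilon>0$ there are smooth $g\ge g^F$, $\delta$ and $u$ such that
\[
R(g,\delta)-|\xi_u|_g^2>R(g^F,\delta^F)-\varepsilon .
\]
\end{thm}

Section \ref{s41} provides frames that are controlled by $\xi_u$ alone. Section \ref{s42} constructs one step of the deformation, and Section \ref{s43} iterates it. We may assume $E\ne0$, and we fix a smooth metric $u_*$ on $E$.

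\subsection{Metrics on the Normal Bundle}\label{s41}

Write $\xi=\xi_u$. The connection $\nabla^u=\nabla^B+\xi$ preserves $u$, so it induces a metric connection on $\cS_u$. The symmetric and skew parts of the equation $(\nabla^B)^2=0$ are
\begin{equation}\label{flat}
d^{\nabla^u}\xi=0,\qquad (\nabla^u)^2(X,X')=-[\xi(X),\xi(X')].
\end{equation}

\begin{lem}\label{frames}
There are constants $D\in\mathbb N$ and $C$, depending only on $(M,F,g^F,u_*)$, with the following properties for every $u$ and every $g\ge g^F$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The bundle $\cS_u$, with its metric and connection, is a parallel subbundle of $M\times\R^D$ with a metric connection $d+\omega$ satisfying
\[
|\omega|_g\le C(1+|\xi|_g),\qquad |d\omega|_g\le C(1+|\xi|_g)^2 .
\]
\item Let $A$ be a section of $\cS_u$ with $|A|\le1$, and let $u'=u(e^A\cdot,e^A\cdot)$. Then
\[
|\xi_{u'}|_g\le|\xi+\nabla^uA|_g+C|A|^2\big(|\xi|_g+|\nabla^uA|_g\big).
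\]
\end{enumerate}
\end{lem}
\begin{proof}
Write $u=u_*(P\cdot,P\cdot)$ with $P$ positive and $u_*$-symmetric. Then $P\nabla^uP^{-1}=\nabla^{u_*}+K$ with $K$ skew, and $\tilde\xi=P\xi P^{-1}$ is symmetric. Computing $P\nabla^BP^{-1}$ in two ways gives
\begin{equation}\label{gauge}
\tilde\xi-K=(\nabla^{u_*}P)P^{-1}+P\xi_{u_*}P^{-1}.
\end{equation}
Take an orthonormal eigenbasis of $P$, with eigenvalues $p_a>0$. The symmetry of $\nabla^{u_*}P$ says that
\[
(p_a+p_b)K_{ab}=(p_b-p_a)(\tilde\xi+\xi_{u_*})_{ab}.
\]
Hence $|K|_g\le|\xi|_g+C$. Identify $\cS_u$ with $\cS_{u_*}$ by conjugation with $P$. Add a fixed complementary Euclidean bundle with a fixed metric connection, and fix an orthonormal trivialization of the sum. This bounds $\omega$, and \eqref{flat} bounds $d\omega+\omega\wedge\omega$.

For (2), apply \eqref{gauge} with $(u_*,u,P)$ replaced by $(u,u',e^A)$ and take symmetric parts. The first order commutators $\frac12[A,\nabla^uA]$ and $[A,\xi]$ are skew, so they drop out.
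\end{proof}

\subsection{One Step of the Deformation}\label{s42}

\begin{defn}
An \emph{$(a,\Lambda,\eta,L)$-profile} is a smooth nondecreasing function $\lambda\colon[0,\infty)\to[a,\Lambda]$ such that $(1+t)\lambda'(t)\le\eta$ and $\lambda=\Lambda$ on $[L,\infty)$. We put
\[
\Phi(t)=\int_0^t\lambda,\qquad \cE_\lambda(g,\delta,u)=R(g,\delta)-\Phi\big(|\xi_u|^2_g\big).
\]
\end{defn}

The essential point below is that the step size $s$ does not depend on the curvature of $g$.

\begin{prop}\label{step}
There is $\Lambda\ge1$, depending only on $(M,F,g^F,u_*)$, with the following property. Given $a,\kappa\in(0,1]$, there is $\eta\in(0,1]$ such that for every $L$ there is $s_0>0$ for which the following holds.

Let $0<s<s_0$ and let $\lambda$ be an $(a,\Lambda,\eta,L)$-profile. Suppose $(g,\delta,u)$ satisfies $g\ge g^F$ and $s|\xi_u|_g^2\le4D$. Then there is $(g',\delta',u')$ with $g'\ge g$, $s|\xi_{u'}|_{g'}^2\le4D$ and
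\begin{equation}\label{gain}
\Theta:=\cE_\lambda(g',\delta',u')-\cE_\lambda(g,\delta,u)\ge\frac{as}{16D}|\xi_u|_g^4-\kappa s .
\end{equation}
\end{prop}
\begin{proof}
Unmarked norms, musical isomorphisms and covariant derivatives refer to $g$. Constants $C$, and those implicit in $O(\cdot)$, depend only on $(M,F,g^F,u_*)$. Constants $C'$ may also depend on $a,\Lambda,L$. The symbol $o(\cdot)$ refers to $s\to0$ and is uniform once $a,\Lambda,L$ are fixed.

{\bf Step 1: Construction.} By Lemma \ref{frames}, we regard $\xi=\xi_u$ as a tuple of one-forms $(\xi_1,\dots,\xi_D)$ with $d\xi=-\omega\wedge\xi$. Put $f_i=\sum_j\inn{\omega_{ij},\xi_j}$ and $(g_0,\delta_0)=(g,\delta)$. Let $\rho>0$ be a small constant.

For $i=1,\dots,D$ in turn, we use Proposition \ref{pde} to find $v_i\colon M\to(-\frac{\pi\rho}2,\frac{\pi\rho}2)$ solving
\begin{equation}\label{equation}
\delta_{i-1}Y_i=h_i-f_i/w_i .
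\end{equation}
Here $\theta_i=\xi_i+dv_i$, the objects $g_i,w_i,Y_i$ are given by \eqref{graphdata} for $(g_{i-1},\theta_i)$, and
\[
z_i=\rho\tan\frac{v_i}\rho,\qquad t_i=|\theta_i|^2_{g_{i-1}}+\frac{z_i^2}s,\qquad \lambda_i=\lambda(t_i),\qquad h_i=\frac{\lambda_iz_i}s .
\]
We then set $\delta_i=\delta_{i-1}-sf_i\theta_i$.

After the last equation is solved, put $t=|\theta|^2+|z|^2/s$ and $\bar\lambda=\lambda(t)$. Note that $t\ge t_i$ and $\bar\lambda\ge\lambda_i$. Let $\chi=\chi_0(s^{2/3}t)$, where $\chi_0$ is a fixed cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and supported in $[0,2)$. Define
\[
\phi_i=\sum_j\omega_{ij}(Y_j),\qquad b_i=\frac{(\bar\lambda-\lambda_i)z_i}s-\phi_i,\qquad X=\chi\sum_ib_iY_i .
\]
With $\Pi$ the orthogonal projection onto $\cS_u$, the new triple is
\[
g'=g_D,\qquad \delta'=\delta_D-s\,g'(X,\cdot),\qquad u'=u(e^{\Pi v}\cdot,e^{\Pi v}\cdot).
\]
Write $\xi'=\xi_{u'}$, $R=R(g,\delta)$ and $R'=R(g',\delta')$. By \eqref{weight} and \eqref{jang},
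\begin{equation}\label{master}
R'-R=s\sum_i\Big\{2Y_i(h_i+\chi b_i)+h_i^2-f_i^2+2\chi b_i\,\delta_DY_i+Q_i\Big\}-s^2|X|_{g'}^2 .
\end{equation}

{\bf Step 2: General bounds.} Put
\[
p=dv=\theta-\xi,\qquad y_i=|\theta_i|_{g_i}=|Y_i|_{g_{i-1}},\qquad m=1+|\xi|+|y| .
\]
Then $|Y_i|\le y_i\le|\theta_i|$, $|\theta|_{g'}\le|y|$ and $sy_i^2<1$. Consequently
\[
sm^2\le C,\qquad|\omega|\le Cm,\qquad |d\omega|+|d\theta|+|f|+|\phi|\le Cm^2 .
\]
Since $\xi+\nabla^u(\Pi v)=\Pi(\theta+\omega v)$, Lemma \ref{frames} gives
\begin{equation}\label{newxi}
|\xi'|_{g'}\le|\theta+\omega v|_{g'}+Cm|v|^2\le|y|+Cm|v|
\end{equation}
whenever $|v|\le1$, with $C$ independent of $\rho$. We now fix $\rho$ so small that $|v|\le1$ and $Cm|v|\le\sqrt{D/s}$. Then $s|\xi'|_{g'}^2\le4D$.

Let $\cN^2=\sum_iw_i^{-2}|\nabla^{g_{i-1}}\theta_i|^2_{g_i}$. By \eqref{Q},
\begin{equation}\label{sumQ}
\sum_iQ_i\ge\cN^2-Cm^4 .
\end{equation}
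On the set $U=\{t<2s^{-2/3}\}\supset\operatorname{supp}\chi$ we have $s|\theta|^2+|z|^2\le2s^{1/3}$. There $g_i-g=O(s|\theta|^2)$ and $\nabla^{g_i}-\nabla=O(s|\theta||\nabla\theta|)$. For small $s$ it follows that, on $U$,
\begin{equation}\label{small}
\begin{gathered}
Y=\theta^\sharp+O(s|\theta|^3),\qquad \nabla Y=\nabla\theta^\sharp+O(s|\theta|^2|\nabla\theta|),\\
|\theta|\le2|y|,\qquad|\nabla\theta|\le2\cN,\qquad \delta_DY_i=h_i-f_i+O(sm^4),\\
|dt|\le C\big(|\theta||\nabla\theta|+|z||p|/s\big).
\end{gathered}
\end{equation}
Finally, the skew symmetry of $\omega$ gives the identity
\begin{equation}\label{skew}
-2\sum_iY_i(\phi_i)=\sum_{i,j}\big\{d\omega_{ij}(Y_j,Y_i)+2\omega_{ij}(\nabla_{Y_j}Y_i)\big\}.
\end{equation}

{\bf Step 3: Points where $t+|\xi|^2<s^{-2/3}$.} Near such a point $\chi=1$. Put
\[
\cG=|p|^2+|z|^2/s+sm^4+s|\nabla\theta|^2 .
\]
A product of two of the quantities $|p|$, $|z|/\sqrt s$, $\sqrt s\,m^2$ and $\sqrt s|\nabla\theta|$ is at most $\cG$. One more factor $\sqrt s\,m$ or $|z|$ makes it $o(\cG)$, because both factors are $O(s^{1/6})$. We use this rule throughout the step.

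By \eqref{small}, $f-\phi=O(m|p|+sm^4)$ and $s^2|X|^2_{g'}=o(\cG)$. Up to $o(\cG)$, we may therefore replace $f_i$ by $\phi_i$ and $\delta_DY_i$ by $h_i-\phi_i$ in \eqref{master}. By \eqref{Q}, we may also replace $Q_i$ by $\tr(\nabla Y_i)^2$. This gives
\begin{equation}\label{fine}
\begin{split}
R'-R={}&2\bar\lambda\sum_i(dz+\omega z)_i(Y_i)+2\sum_iz_iY_i(\bar\lambda)+\sum_i(2\bar\lambda-\lambda_i)\lambda_i\frac{z_i^2}s\\
&+s\sum_i\big\{\tr(\nabla Y_i)^2-2Y_i(\phi_i)+\phi_i^2\big\}+o(\cG).
\end{split}
\end{equation}
Since $dz_i=(1+z_i^2/\rho^2)p_i$, the first term is $2\bar\lambda\inn{\theta,p+\omega z}+o(\cG)$. The second is bounded in absolute value by $C\eta|z||\theta||dt|/(1+t)\le C\eta\cG$. The third is at least $a^2|z|^2/s$.

For the fourth term, let $\widehat\nabla=\nabla+\omega$ and $\varOmega=d\omega+\omega\wedge\omega$. By \eqref{skew},
\[
\sum_i\big\{\tr(\nabla Y_i)^2-2Y_i(\phi_i)+\phi_i^2\big\}=\sum_i\tr\big((\widehat\nabla Y)_i\big)^2+\sum_{i,j}\varOmega_{ij}(Y_j,Y_i).
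\]
After multiplying by $s$, we may replace $Y$ by $\theta^\sharp$ in the first sum on the right and by $\xi^\sharp$ in the second, at a cost $o(\cG)$. The skew part of $\widehat\nabla\theta$ is $\frac12\omega\wedge p=O(m|p|)$. Moreover, \eqref{flat} shows that, in an orthonormal frame $(e_b)$ of $F$,
\[
\sum_{i,j}\varOmega_{ij}(\xi_j^\sharp,\xi_i^\sharp)=\sum_{b,c}\big|[\xi(e_b),\xi(e_c)]\big|^2\ge0 .
\]
We conclude that
\begin{equation}\label{fineR}
R'-R\ge2\bar\lambda\inn{\theta,p+\omega z}+\frac{a^2|z|^2}s+s|\widehat\nabla\theta|^2-(C\eta+o(1))\cG .
\end{equation}

We turn to $\Phi$. Put $t_0=|\theta|^2$ and $\lambda_0=\lambda(t_0)$. For $x\ge0$, the profile condition gives $|\lambda(x)-\lambda_0|\le\eta\big|\log\frac{1+x}{1+t_0}\big|$. Integrating, we get
\begin{equation}\label{taylor}
0\le\Phi(x)-\Phi(t_0)-\lambda_0(x-t_0)\le\eta\frac{(x-t_0)^2}{1+t_0}.
\end{equation}
We have $|\theta|^2_{g'}=t_0-s\sum_{i,j}\theta_j(Y_i)^2$. Keeping the terms with $i=j$ and using \eqref{newxi}, we obtain
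\[
|\xi'|_{g'}^2\le x_1+o(\cG),\qquad x_1=t_0+2\inn{\theta,\omega z}-s|\theta|^4/D .
\]
In particular, $x=\max\{x_1,0\}$ equals $x_1+o(\cG)$. Also,
\[
\frac{(x-t_0)^2}{1+t_0}\le C(m^2|z|^2+s^2m^6)=o(\cG).
\]
Apply the upper bound in \eqref{taylor} to this $x$, and the lower bound to $|\xi|^2=t_0-2\inn{\theta,p}+|p|^2$. Since $\Phi$ is increasing and $\Lambda$-Lipschitz,
\begin{equation}\label{finePhi}
\Phi(|\xi|^2)-\Phi(|\xi'|^2_{g'})\ge-2\lambda_0\inn{\theta,p+\omega z}+a|p|^2+\frac{as}D|\theta|^4-o(\cG).
\end{equation}
The inequality $\log(1+r^2)\le r$ for $r\geq 0$ gives $0\le(\bar\lambda-\lambda_0)|\theta|\le\eta|z|/\sqrt s$. So the first terms on the right of \eqref{fineR} and \eqref{finePhi} cancel up to $C\eta\cG$. Therefore
\[
\Theta\ge\cP-(C\eta+o(1))\cG,\qquad \cP=a|p|^2+\frac{a^2|z|^2}s+\frac{as}D|\theta|^4+s|\widehat\nabla\theta|^2 .
\]
As $s|p|^2\le1$, we have $\cG\le C(a^{-2}\cP+s)$ and $\cP\ge\frac{as}{8D}|\xi|^4$. Choose $\eta$ small in terms of $a$ and $\kappa$. Then $\Theta\ge\frac12\cP-\kappa s$ for small $s$, which proves \eqref{gain}.

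{\bf Step 4: Points where $t+|\xi|^2\ge s^{-2/3}$.} Here the size of $\Lambda$ will absorb the terms containing $\omega$. Put
\[
\cH=sm^4+|z|^2/s+|\xi^\sharp-Y|^2 .
\]
We first note that
\begin{equation}\label{large}
\cH\ge C^{-1}s^{-1/3}.
\end{equation}
This is clear if $s|y|^2\ge\frac12$. Otherwise $g'^{-1}\ge\frac12g^{-1}$, so $|\theta|^2\le2|y|^2$ and $s^{-2/3}\le2m^2+|z|^2/s$.

Write $s(h_i+\chi b_i)=\ell_iz_i-s\chi\phi_i$, where $\ell_i=\lambda_i+\chi(\bar\lambda-\lambda_i)$. We claim that
\begin{equation}\label{each}
2Y_i(\ell_iz_i)+sh_i^2\ge2\Lambda p_i(Y_i)+(\Lambda^2-C\Lambda)\frac{z_i^2}s-C'\big(\sqrt s\,\cN+\sqrt\cH\big).
\end{equation}
Suppose first that $t_i\ge L$. Then $\lambda_i=\ell_i=\Lambda$ and $d\ell_i=0$ at the point. The claim follows from $dz_i=(1+z_i^2/\rho^2)p_i$ and $p_i(Y_i)\ge-\xi_i(Y_i)\ge-C/s$.

Suppose next that $t_i<L$. Then $|z_i|\le\sqrt{Ls}$ and $y_i\le|\theta_i|_{g_{i-1}}\le\sqrt L$. Hence
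\[
|p_i(Y_i)|\le C'\sqrt\cH,\qquad |Y_i(t_i)|\le C'\big(\cN+\sqrt{\cH/s}\big).
\]
On $U$, \eqref{small} gives $|p|\le C\sqrt\cH$ and
\[
|d\chi|+|d\bar\lambda|\le\frac{C|dt|}{1+t}\le C\big(\cN+\sqrt{\cH/s}\big).
\]
Thus $Y_i(\ell_iz_i)$, $sh_i^2$, $p_i(Y_i)$ and $z_i^2/s$ are all bounded in absolute value by $C'(\sqrt s\,\cN+\sqrt\cH)$. This proves \eqref{each}.

The other terms of \eqref{master} that contain $\chi$ vanish outside $U$. On $U$ we have $|\phi|\le Cm|\theta|$ and $|p|\le3m$. So \eqref{small} and \eqref{skew} give
\[
s\Big|\sum_iY_i(\chi\phi_i)\Big|\le C\big(sm^4+sm^2\cN+m^2|z|\big).
\]
Since $(\bar\lambda-\lambda_i)\lambda_i\ge0$ and $|(\bar\lambda-\lambda_i)z_i|\le\Lambda\sqrt{Ls}$, we also have
\[
s\chi b_i\,\delta_DY_i\ge-C\big(\Lambda m^2|z|+sm^4\big),\qquad s^2|X|^2_{g'}\le C'+Csm^4 .
\]
Insert these estimates in \eqref{master}, and use \eqref{sumQ} to absorb the terms linear in $\cN$. The result is
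\[
R'-R\ge2\Lambda\sum_ip_i(Y_i)+(\Lambda^2-C\Lambda)\frac{|z|^2}s-C\Lambda m^2|z|-Csm^4-C'\sqrt\cH .
\]
From $\Lambda(x-L)\le\Phi(x)\le\Lambda x$ and \eqref{newxi}, we get
\[
\Phi(|\xi|^2)-\Phi(|\xi'|_{g'}^2)\ge\Lambda\big(|\xi|^2-|y|^2\big)-C\Lambda m^2|z|-C' .
\]
Now $\theta_i(Y_i)=w_iy_i^2$ and $w_i=(1-sy_i^2)^{-1/2}\ge1+\frac12sy_i^2$. Therefore
\[
2p_i(Y_i)+|\xi_i|^2-y_i^2\ge|\xi_i^\sharp-Y_i|^2+sy_i^4 .
\]
Because $sm^2\le C$, the sum over $i$ of the right side is at least $C^{-1}(sm^4+|\xi^\sharp-Y|^2)-1$. By Young's inequality, the terms $C\Lambda m^2|z|$ cost at most $\frac12\Lambda^2|z|^2/s+Csm^4$, with a new $C$ that is still independent of $\Lambda$. Altogether,
\[
\Theta\ge\Big(\frac\Lambda C-C\Big)\big(sm^4+|\xi^\sharp-Y|^2\big)+\Big(\frac{\Lambda^2}2-C\Lambda\Big)\frac{|z|^2}s-C'\sqrt\cH .
\]
Fix $\Lambda$ so that both coefficients are at least $2$. For small $s$, \eqref{large} gives $\Theta\ge\cH\ge s|\xi|^4$. This completes the proof of \eqref{gain}.
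\end{proof}

\subsection{Iteration and Proof of Theorem \ref{transfer}}\label{s43}

\begin{proof}[Proof of Theorem \ref{stretch}]
Let $\Lambda$ be given by Proposition \ref{step}, and put $t_*=\max|\xi_{u_*}|^2_{g^F}$. Choose $a$, then $T$, then $\kappa$, so that
\[
at_*+\frac{4D\Lambda^2}{aT}+\kappa T<\varepsilon .
\]
Let $\eta$ be the corresponding constant. Since $\int^\infty dt/(1+t)$ diverges, for some $L$ there is an $(a,\Lambda,\eta,L)$-profile $\lambda^0$ that equals $a$ on $[0,t_*]$.

Take a large integer $J$ and put $s=T/J$, so that $s<s_0$ and $st_*\le4D$. The functions $\lambda^j=(1-\frac jJ)\lambda^0+\frac jJ\Lambda$ are profiles with the same parameters. Starting from $(g^F,\delta^F,u_*)$, apply Proposition \ref{step} with $\lambda^1,\dots,\lambda^J$ in turn. Before the $j$th step, replacing $\lambda^{j-1}$ by $\lambda^j$ lowers $\cE$ by at most
\[
\frac\Lambda J|\xi|^2\le\frac{as}{16D}|\xi|^4+\frac{4D\Lambda^2}{asJ^2}.
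\]
The first term on the right is recovered by \eqref{gain}. So the final triple satisfies
\[
R(g,\delta)-\Lambda|\xi_u|_g^2\ge R(g^F,\delta^F)-at_*-\frac{4D\Lambda^2}{aT}-\kappa T .
\]
Multiply $g$ by a constant slightly larger than $1$. Then approximate $(g,\delta,u)$ in the leafwise $C^2$ norm by smooth data, by mollifying in foliation charts. Since $\Lambda\ge1$, the theorem follows.
\end{proof}

\begin{cor}\label{ambient}
Let $\bar g$ be a Riemannian metric on $M$, let $\delta^F$ be a smooth weighted divergence on $F$, and let $\varepsilon>0$. There are a Riemannian metric $G\ge\bar g$ and a smooth weighted divergence $\delta$ on $TM$ with $R(G,\delta)>R(\bar g|_F,\delta^F)-\varepsilon$.
\end{cor}
\begin{proof}
Combine Theorem \ref{stretch} with Lemma \ref{adiabatic}, using the $\bar g$-orthogonal complement of $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
We may assume that $M$ is connected. Apply Corollary \ref{ambient} with $\delta^F=\diver_{g^F}$. By Lemma \ref{spectral}, the operator $-4\Delta_G+k_G-k^F+\varepsilon$ is positive. If $\phi>0$ is its first eigenfunction, then $f=-2\log\phi$ has the required property.

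Suppose $k^F>0$, and take $\varepsilon<\min k^F$. If $n=\dim M\ge3$, the conformal Laplacian $-\frac{4(n-1)}{n-2}\Delta_G+k_G$ is positive. Hence $G$ is conformal to a metric of positive scalar curvature. If $n=2$, then $F=TM$.
\end{proof}

\section{Cores and Leafwise Band Width}\label{s5}

In Section \ref{s51}, we turn a violation of \eqref{width} into a differential inequality on the ambient band. Section \ref{s52} extracts a core from this inequality, and Section \ref{s53} finishes the proofs. Put $n=\dim W$.

\subsection{An Ambient Potential}\label{s51}

\begin{prop}\label{potential}
Assume \eqref{bounds} and $\wid_F(W)>t_+-t_-$. Fix a complement of $F$ with a metric $g^\perp$. There are $c>0$, a metric $g$ on $F$, and $h\in C^\infty(\Int W)$ tending to $\pm\infty$ at $\partial_\pm W$, with the following property. For every small $\beta>0$, there are a Riemannian metric $G\ge g\oplus\beta^{-2}g^\perp$ and a weighted divergence $\delta$ on $TW$, both smooth up to the boundary, such that
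\begin{equation}\label{star}
R(G,\delta)+h^2-2|dh|_G\ge2c(1+h^2).
\end{equation}
\end{prop}
\begin{proof}
In Steps 1 and 2, derivatives are taken along the leaves.

{\bf Step 1: The sharp constant.} By \cite[Cor.~2.2]{Che26}, $\wid_F(W)$ is the limit as $\beta\to0$ of the widths of $g^F\oplus\beta^{-2}g^\perp$. Smoothing a distance function, we obtain a small $\epsilon>0$ and a smooth function
\[
t\colon W\to[t_--\epsilon,t_++\epsilon]\subset\Big(-\frac\pi{\alpha q},\frac\pi{\alpha q}\Big)
\]
with $|dt|_{g^F}<1$ and $t=t_\pm\pm\epsilon$ on $\partial_\pm W$. The function $h_0(t)=(q-1)\alpha\tan\frac{\alpha qt}2$ satisfies
\[
2h_0'=\alpha^2q(q-1)+\frac q{q-1}h_0^2>\frac{2h_0^2}{q-1}.
\]
Choose $\varphi(t)$ with $\varphi'=h_0/(q-1)$, and put
\[
g=e^{2\varphi}g^F,\qquad \delta^F=\diver_g-(q-1)\,d\varphi,\qquad h=e^{-\varphi}h_0 .
\]
The conformal change formula gives $e^{2\varphi}R(g,\delta^F)=k^F-(q-1)|d\varphi|^2_{g^F}$. Therefore
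\[
e^{2\varphi}\big(R(g,\delta^F)+h^2-2|dh|_g\big)>k^F-\frac{h_0^2}{q-1}+h_0^2-2\Big(h_0'-\frac{h_0^2}{q-1}\Big)\ge0 .
\]
The outward leafwise $g$-unit normal satisfies $\delta^F\nu=(q-1)e^{-\varphi}H^F$. So $\delta^F\nu\pm h>0$ on $\partial_\pm W$.

{\bf Step 2: Removing the boundary condition.} By transversality, leafwise distance gives a smooth collar coordinate $r\in[0,r_0]$ with $|dr|_g=1$ and $\partial_+W=\{r=r_0\}$. For small $r_0$ we have $\delta^F(\nabla r)+h\ge c_1>0$ on the collar.

Choose smooth nondecreasing functions $b(r)$ and $e(r)$ as follows. The function $b$ vanishes near $0$ and equals a constant $b_0$ on $[\frac{r_0}2,r_0]$. The function $e$ vanishes on $[0,\frac{r_0}2]$ and equals $4/(r_0-r)$ near $r_0$. Replace $\delta^F$ by $\delta^F-b\,dr$ and $h$ by $h+b+e$. By \eqref{weight}, this increases $R+h^2-2|dh|$ by at least
\[
2b\big(\delta^F(\nabla r)+h\big)+2e(b+h)+e^2-2e' ,
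\]
written in terms of the old data. If $b_0$ is large, this is at least $e^2/2$. Do the same at $\partial_-W$ with $-h$ in place of $h$. The new data satisfy
\[
R(g,\delta^F)+h^2-2|dh|_g\ge4c(1+h^2)
\]
for some $c>0$. The differential of $h$ on all of $TW$ is $O(1+h^2)$.

{\bf Step 3: Transfer.} Using a foliated collar, embed $(W,F)$ in its foliated double, and extend $g$, $g^\perp$ and $\delta^F$ smoothly. Apply Corollary \ref{ambient} with $\bar g=g\oplus\beta^{-2}g^\perp$ and $\varepsilon=c$. The $G$-norm of the full differential of $h$ exceeds the $g$-norm of its leafwise part by at most $C\beta(1+h^2)$. So \eqref{star} holds for small $\beta$.
\end{proof}

\subsection{Construction of a Core}\label{s52}

The foliation plays no role in this subsection. We let a capillary graph blow up along two hypersurfaces, as in \cite{SY81,Eic09}. These may be singular, and we replace them by smooth hypersurfaces with positive weighted mean curvature. For a related unweighted smoothing, see \cite{Gro14}.

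\begin{prop}\label{core}
Let $G$ and $\delta$ be smooth on a band $W$. Suppose $h\in C^\infty(\Int W)$ tends to $\pm\infty$ at $\partial_\pm W$ and satisfies \eqref{star}. Then there are a core $V$ and a smooth weighted divergence $\delta'$ on $V$ with $R(G,\delta')\ge c$ and $\delta'\nu>0$ on $\partial V$, where $\nu$ points outward.
\end{prop}

Call a set \emph{almost minimizing} if any compactly supported change lowers its perimeter by at most a constant times the volume changed. We use the following standard facts; see \cite[Chs.~21, 26, 28]{Mag12}, \cite[Ch.~17]{Giu84} and \cite{BG72}.
\begin{enumerate}[label=(\alph*)]
\item Uniformly almost minimizing sets subconverge to an almost minimizing set. Their boundaries converge locally in the Hausdorff sense, and in $C^1$ near regular points of the limit.
\item A boundary point that is touched by a ball from one side is regular.
\item A minimizing set in Euclidean space that has nonempty boundary and contains a half-space is a half-space.
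\item The regular part of a minimizing boundary in Euclidean space is connected, dense and real analytic.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{core}]
{\bf Step 1: A graph that blows up.} Extend $G$ and $\delta$ to the double of $W$. Choose $r_1$ below the injectivity radius and so small that $\partial W$ has a normal collar of width $3r_1$ on each side. On a ball $B(x,r_1)$, the hemisphere function $\sigma=(r_1^2-\dist(x,\cdot)^2)^{1/2}$ satisfies $|\delta Y_\sigma|\le C_1$, where $Y_\sigma=\nabla\sigma/\sqrt{1+|d\sigma|^2}$. Put $h_1=C_1+c+1$.

Choose $r_2<r_1$ such that $\pm h\ge h_1$ on the inner $2r_2$-collar of $\partial_\pm W$. Let $\hat h$ be a smooth function on the double that equals $h$ on $W$ outside the inner $r_2$-collars. We also require $\pm\hat h\ge h_1$ on the inner $2r_2$-collar and the outer $2r_1$-collar of $\partial_\pm W$. For $\tau\in(0,1)$, Proposition \ref{pde} gives a smooth solution $v=v_\tau$ of
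\[
\delta Y=c\tanh v+\tau v-\hat h,\qquad Y=\nabla v/w,\quad w=\sqrt{1+|dv|^2}.
\]
The maximum principle bounds $\tau v$, and hence $\diver Y$, independently of $\tau$.

Suppose $\hat h\ge h_1$ on a ball of radius $r_1$. The minimum of $v-\sigma$ on this ball is interior, and there $\delta Y\ge-C_1$. So $v\ge\tau^{-1}-r_1$ on the ball. Together with the symmetric argument, this shows that $v_\tau\to\pm\infty$ on the inner $2r_2$-collars.

Next put $\gamma(v)=-2\log\cosh v$, so that $|\gamma'|,|\gamma''|\le2$, and let $A=G^{-1}-Y\otimes Y$. At a maximum of $\log w+\gamma(v)$, \eqref{angle} gives $\nabla_YY=-\gamma'Y/w$. At the same point,
\[
\diver\big(A\,d\gamma(v)\big)=(\gamma''+\gamma'^2)|Y|^2+\gamma'w^{-1}\diver Y
\]
is bounded. Since $dv$ is closed, $\tr(\nabla Y)^2\ge0$. So \eqref{bochner} and \eqref{angle} give $Y(\delta Y)\le C$ at this point. But $Y(\delta Y)\ge c(w-1)\sech^2v-C$. Hence $w\sech^2v\le C$ everywhere, and the functions $\tanh v_\tau$ are uniformly Lipschitz.

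A subsequence therefore converges to a continuous function $v\colon W\to[-\infty,\infty]$. The sets $\Omega_\pm=\{v=\pm\infty\}$ are disjoint closed neighborhoods of $\partial_\pm W$. On $U=\{|v|<\infty\}$, the function $v$ is smooth and $\delta Y=c\tanh v-h$. Define $\delta'=\delta+G(hY,\cdot)$ on $U$. By \eqref{weight} and \eqref{star},
\[
R(G,\delta')\ge R(G,\delta)+h^2-2|dh|-2c|h|\ge c .
\]
Write $\delta'=\diver-\zeta'$. The form $\zeta'$ is bounded on $U$.

The subgraphs of $v_\tau$ are uniformly almost minimizing, since their normals extend to unit vector fields of bounded divergence. So the subgraph $S$ of $v$ is almost minimizing. Its downward translates converge to $\Omega_+\times\R$. Let $\Sigma$ be the topological boundary of $\Omega_+$ in $\Int W$. By continuity of $v$, each point of $\Sigma\times\R$ is a limit of points of the translated graphs. By (a) and elliptic regularity, $\Omega_+$ is almost minimizing with boundary $\Sigma$, and
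\begin{equation}\label{bubble}
\delta\nu=c-h
\end{equation}
on the regular part of $\Sigma$, where $\nu$ points into $\Omega_+$.

{\bf Step 2: A hull.} For a smooth function $\psi$, put
\[
\cL\psi=\min_P\tr_P\nabla^2\psi-\zeta'(\nabla\psi),
\]
where $P$ ranges over tangent hyperplanes. The operator $\cL$ is superadditive. For small $r>0$, let
\[
K=\{x\in W:\dist(x,\Omega_+\cup\Omega_-)\ge r\},\qquad K_0=\{v=0\}\subset\Int K .
\]
Let $\mathcal A$ consist of the smooth functions $\psi\ge0$ on $U$ that vanish on $K_0$ and satisfy $\cL\psi>0$ on $K\cap\{\psi>0\}$. Such functions have $\cL\psi\ge0$ on $K$, so $\mathcal A$ is closed under sums. Let $Z$ be the set of their common zeros in $K$. For each compact subset of $K\setminus Z$, some member of $\mathcal A$ is positive on it.

The set $Z$ satisfies an analogue of Rossi's local maximum principle:
\begin{equation}\label{rossi}
\text{if $\varphi|_Z$ has a local maximum at $x\in Z\setminus K_0$, then $\cL\varphi(x)\le0$.}
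\end{equation}
Suppose otherwise. Subtract $\dist(x,\cdot)^4$ and a constant from $\varphi$. We can then find a closed ball $B\subset U\setminus K_0$ about $x$ such that $\cL\varphi>0$ on $B$, $\varphi(x)>0$, and $\varphi<0$ on $Z\cap B'$. Here $B'$ is $B$ minus the concentric open ball of half the radius.

Compose $\varphi$ with a smooth convex nondecreasing function that vanishes exactly on $(-\infty,0]$, and cut the result off inside $B'$. Call this function $\psi_1$. Choose $\psi_2\in\mathcal A$ positive on $K\cap B'\cap\{\varphi\ge0\}$. Then $\psi_1+T\psi_2\in\mathcal A$ for large $T$. This function is positive at $x$, a contradiction.

{\bf Step 3: For small $r$, no point of $Z$ has distance $r$ from $\Omega_+\cup\Omega_-$.} Suppose not. By symmetry, we may assume that there are $x_r\in Z$ and $p_r\in\Sigma$ with $\dist(x_r,p_r)=r$, for a sequence $r\to0$.

Rescale by $1/r$ about $p_r$ and pass to a subsequence. Then $\Omega_+$ converges to a minimizing set in $\R^n$ with boundary $\Sigma_\infty\ni0$. The points $x_r$ converge to a unit vector $e$. The sets $Z$ converge to a closed set $Z_\infty\ni e$ at distance at least $1$ from $\Sigma_\infty$. By (b), $\Sigma_\infty$ is smooth near $0$, with normal $e$ at $0$.

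Near $e$, the set $Z_\infty$ lies on one side of the minimal hypersurface $\Sigma_\infty+e$. It inherits \eqref{rossi} with $\zeta'=0$. By the strong maximum principle for closed sets with this property \cite[\S7]{Whi16}, it contains a neighborhood of $e$ in $\Sigma_\infty+e$. So each $y\in\Sigma_\infty$ near $0$ is a nearest point of $\Sigma_\infty$ to $y+e$, and $e$ is normal at $y$. By (d), $\Sigma_\infty=e^\perp$.

Now rescale $S$ by $1/r$ about $(x_r,v(x_r))$. The limit is minimizing, has a boundary point at the origin, and contains a vertical half-space with outer normal $e$. By (c) and (a), $Y(x_r)\to-e$.

By (b), $p_r$ is a regular point of $\Sigma$. Choose a small hypersurface in $\Omega_+$, tangent to $\Sigma$ at $p_r$, whose second fundamental form there differs from that of $\Sigma$ by $rG$. The distance $\varrho$ from this hypersurface is smooth near $x_r$, and $\varrho|_Z$ has a minimum at $x_r$. The Riccati equation and \eqref{bubble} give $\delta(-\nabla\varrho)\ge c-h-Cr$ at $x_r$. Since $\inn{Y,-\nabla\varrho}\to1$ at $x_r$,
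\[
\delta'(-\nabla\varrho)\ge c-h+h\inn{Y,-\nabla\varrho}-Cr>0
\]
for small $r$. For large $T$, the function $\varphi=e^{-T\varrho}$ then satisfies $\cL\varphi=T\varphi\,\delta'(-\nabla\varrho)>0$ at $x_r$. This contradicts \eqref{rossi}.

{\bf Step 4: The core.} By Step 3, some $\psi\in\mathcal A$ is positive at all points at distance $r$ from $\Omega_+\cup\Omega_-$. For a small regular value $\epsilon>0$, the set $V=K\cap\{\psi\le\epsilon\}$ is a smooth compact domain containing $K_0$. The sign of $v$ divides $W\setminus V$ into two open sets, so $V$ is a core. On its boundary, $\delta'\nu\ge\cL\psi/|d\psi|>0$.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{product}}\label{s53}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose \eqref{width} fails. Propositions \ref{potential} and \ref{core} and Lemma \ref{spectral} give a core $V$ such that, for all Lipschitz $\phi$,
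\begin{equation}\label{robin}
\int_V\big(4|d\phi|^2+k_G\phi^2\big)+2\int_{\partial V}(\diver\nu)\phi^2\ge c\int_V\phi^2 .
\end{equation}

(1) If $n=2$, the Gauss--Bonnet theorem shows that the components of $V$ are discs, and these carry hemisphere metrics. If $n\ge3$, replace $4$ by $\frac{4(n-1)}{n-2}$ in \eqref{robin}. On each component, let $\phi>0$ be a first eigenfunction of this quadratic form. Then $\phi^{4/(n-2)}G$ has positive scalar curvature and minimal boundary. Both cases contradict the hypothesis.

(2) Replacing $W$ by $W\times\bS^1$ if necessary, assume that $n$ is odd. In Proposition \ref{potential}, $c$ and $g$ do not depend on $\beta$. So we can choose first $\mathbf E$ and then $\beta$ to make the twisting term in the Lichnerowicz formula of $G$ smaller than $c/4$.

Let $\partial_-V$ be the part of $\partial V$ facing $\partial_-W$. It is bordant to $\partial_-W$ in $W$. Consider the twisted Dirac operator on $V$ with the local boundary condition of \cite{CZ24}. Its index is $\pm\inn{\widehat A(\partial_-V)\operatorname{ch}\mathbf E,[\partial_-V]}\ne0$ by \cite[Cor.~3.10]{CZ24}. For a nonzero element $\psi$ of its kernel, the Lichnerowicz formula with boundary \cite[\S4]{CZ24} gives
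\[
\int_V\big(4|\nabla\psi|^2+k_G|\psi|^2\big)+2\int_{\partial V}(\diver\nu)|\psi|^2<c\int_V|\psi|^2 .
\]
By Kato's inequality, this contradicts \eqref{robin} with $\phi=|\psi|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Taking $F=TW$ shows that (2) implies (3). Long pieces of the infinite cyclic cover of $N\times\bS^1$ show that (3) implies (1).

Suppose (2) fails. By Theorem \ref{main}, some core $V$ has positive scalar curvature and minimal boundary. Its double $DV$ then admits positive scalar curvature \cite{BH23}. We use a bordism argument in the manner of \cite{Rad23}.

Choose a smooth function $x\colon W\to[-2,2]$ that equals $\pm2$ on $\partial_\pm W$, has $\pm1$ as regular values, and satisfies $V=\{|x|\le1\}$. Then
\[
DV\cong\{(p,y)\in W\times\R: x(p)^2+y^2=1\}.
\]
Take a homotopy rel $\partial W$, transverse to $\pm1$, from $x$ to twice the projection onto $[-1,1]$. The same equation defines a two-sided hypersurface $B\subset W\times\R\times[0,1]$, which is a bordism from $DV$ to $N\times\bS^1$. The projection to $N$ and the map $(x,y)$ define a retraction $B\to N\times\bS^1$. The stable tangent bundle of $B$ is pulled back from that of $N\times\bS^1$ by this retraction.

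If $\dim N\ge4$, surgeries in the interior of $B$ therefore make the inclusion of $N\times\bS^1$ two-connected. Then $N\times\bS^1$ is obtained from $DV$ by surgeries of codimension at least three. So it admits positive scalar curvature by \cite{GL80}; see \cite{EF21} for this form of the bordism theorem.

Let $\dim N\le3$. The map $DV\to N\times\bS^1$ has degree one, which is impossible if $N$ is a circle. Otherwise, minimize area in $DV$ in the homology class dual to the pullback of the generator of $H^1(\bS^1;\mathbb Z)$. By \cite{SY79}, some component of the minimizer has positive scalar curvature and maps to $N$ with nonzero degree. If $\dim N=2$, then $N$ is a sphere. If $\dim N=3$, the classification of three-manifolds of positive scalar curvature shows that this component is rationally inessential. Hence $N$ has no aspherical prime summand, and it admits positive scalar curvature by the same classification. In every case (1) fails.
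\end{proof}

\end{document}
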